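\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\Hit}{\mathcal H}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}

\begin{document}

\begin{center}
{\Large\bf The integral generalized Hodge conjecture for moduli spaces of bundles on a very general curve}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Let $C$ be a very general complex curve of genus $g\geq 2$. Let $X$ be the moduli space of stable vector bundles on $C$ of coprime rank and degree, with or without fixed determinant. We prove Grothendieck's generalized Hodge conjecture for $X$ with \emph{integer} coefficients, in every rank and every cohomological degree (Theorem \ref{thm-main}). It holds in its strongest form: an integral class lying in a Hodge substructure of coniveau $c$ is a sum of Gysin images of integral classes on smooth varieties of dimension at most $\dim X-c$ (Corollary \ref{cor-coniveau}). The integral Hodge conjecture for $X$ is a special case.

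The proof occupies Sections \ref{sec-main}--\ref{sec-diagonal}. In Section \ref{sec-higgs} we obtain the same result for the moduli space of stable Higgs bundles. In Section \ref{sec-special} the curve is arbitrary. We show there that the integral cohomology of the moduli space is the tensor product of those of the Jacobian and of the fixed determinant space, by means of mutually inverse integral algebraic correspondences. We also prove the integral Hodge conjecture on the fixed determinant space for cycles of dimension or codimension at most five. For special curves the remaining degrees are only reduced to a power of the Jacobian.

The corresponding statements with rational coefficients are well known. The Hodge conjecture for $X$ is due to Balaji, King and Newstead in rank two \cite{BKN}, and to Biswas and Narasimhan in every rank \cite{BN}. Arapura proved the generalized Hodge conjecture \cite{Ar}. The rational Chow motive of $X$ was studied by del Ba\~no \cite{dB} and by Fu, Hoskins and Pepin Lehalleur \cite{FHP}.

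Over $\Z$ both conjectures are false in general. Engel, de Gaay Fortman and Schreieder showed that the integral Hodge conjecture fails for a very general principally polarized abelian variety of dimension at least four \cite{EGS}. Benoist and Ottem showed that a class supported in codimension $c$ need not come from a smooth variety of codimension $c$ \cite{BO}. On the positive side, Beckmann and de Gaay Fortman proved the integral Hodge conjecture for one-cycles on products of Jacobians \cite{BG}. The fixed determinant moduli space is rational \cite{KS}, and so satisfies it in dimension one and in codimension two \cite{SV}. We know of no published result for these moduli spaces which covers all degrees.

Our geometric tool is the formula for the diagonal as a Chern class of a complex of extensions, due to Ellingsrud and Str{\o}mme \cite{ES}, to Beauville \cite{Be} and, for Higgs bundles, to Markman \cite{Ma1}. Markman derived integral generators of cohomology rings from it in \cite{Ma2}. We use it to extend the diagonal to the Quot schemes of Bifet, Ghione and Letizia \cite{BGL}, which are also the basis of \cite{dB,Ar}. Two difficulties remain. Fixing the determinant introduces denominators dividing the rank, and the decomposition of the cohomology into irreducible Hodge structures is not defined over $\Z$. We overcome both by showing that the cohomology has a good filtration as a representation of the symplectic group over $\Z$.

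\section{Integral classes in terms of correspondences with the Jacobian}
\label{sec-main}

Cohomology and algebraic cycles have coefficients in $\Z$, unless stated otherwise. Let $C$ be a smooth connected complex projective curve of genus $g\geq 2$, with a point $p$. Denote its Jacobian by $J$ and its symmetric powers by $C^{(n)}$. For coprime $r$ and $d$, let $U=U(r,d)$ be the moduli space of stable bundles of rank $r$ and degree $d$. Let $N=N(r,L)\subset U$ be the locus of bundles with determinant $L$. Both are smooth and projective, and there is a universal bundle on $U\times C$. Note that $J=U(1,0)$.

Set $V:=H^1(C)=H^1(J)$ and let $G$ be the group scheme $\Sp(V)$ over $\Z$. We call $C$ \emph{Hodge general} if the Hodge group of $V_\Q$ is $G_\Q$. A very general curve is Hodge general \cite{BN,Ar}. A class in $H^k(X)$ has \emph{Hodge coniveau $\geq c$} if its image in $H^k(X,\Q)$ lies in a Hodge substructure all of whose types $(a,b)$ satisfy $a,b\geq c$.

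\begin{thm}
\label{thm-main}
Assume that $C$ is Hodge general. Let $X$ be a finite product of varieties of the form $U(r,d)$, $N(r,L)$ or $C^{(n)}$, with rank and degree coprime in each factor.
\begin{enumerate}
\item Every integral Hodge class on $X$ is the class of an algebraic cycle.
\item Every class in $H^k(X)$ of Hodge coniveau $\geq c$ is a finite sum of classes $\Gamma_*(y)$, where
\[
y\in H^l(J^n),\qquad l\leq k-2c,
\]
and $\Gamma$ is an algebraic cycle on $J^n\times X$.
\end{enumerate}
\end{thm}

A class on a smooth variety $X$ has \emph{coniveau $\geq c$} if it vanishes on the complement of a closed subset of codimension $\geq c$. Following \cite{BO}, it has \emph{strong coniveau $\geq c$} if it is a sum of push-forwards by proper morphisms from smooth varieties of dimension $\leq \dim X-c$.

\begin{cor}
\label{cor-coniveau}
For $X$ as in Theorem \ref{thm-main}, the filtrations of $H^k(X)$ by strong coniveau, by coniveau and by Hodge coniveau coincide.
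\end{cor}

\begin{proof}
On any smooth projective variety, strong coniveau $\geq c$ implies coniveau $\geq c$, which implies Hodge coniveau $\geq c$. It remains to treat a class $\Gamma_*(y)$ as in the Theorem. We may assume that $\Gamma$ is a subvariety. Its dimension is then $\dim X-(k-l)/2\leq\dim X-c$. Let $\widetilde\Gamma$ be a resolution, with projections $u$ to $J^n$ and $v$ to $X$. Then $\Gamma_*(y)=v_*u^*(y)$.
\end{proof}

\begin{rem}
\begin{enumerate}
\item Part 2 of the Theorem is an integral statement about the niveau filtration of Vial \cite{Vi}.
\item Here is an example of the divisibility asserted in part 1. Let $\psi_1,\dots,\psi_{2g}\in H^{2i-1}(N)$ be the K\"unneth components of the $i$-th Chern class of a universal bundle, along a symplectic basis of $V$. Set $\gamma:=\sum_{a=1}^g\psi_a\psi_{a+g}$. Then $\gamma^k/k!$ is an integral Hodge class for all $k$, and hence is algebraic.
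\end{enumerate}
\end{rem}

We call a homomorphism $H^*(X)\to H^*(Y)$ \emph{algebraic} if it is induced by a cycle of pure dimension on $X\times Y$. Here $X$ is smooth and projective and $Y$ is smooth. We say that $X$ is \emph{$J$-split} if the identity of $H^*(X)$ is a finite sum of compositions of algebraic homomorphisms
\begin{equation}
\label{eq-split}
H^*(X)\longrightarrow H^*(J^n)\longrightarrow H^*(X).
\end{equation}
In that case $H^*(X)$ is torsion free. A product of $J$-split varieties is $J$-split, by the K\"unneth formula. One may replace the varieties $J^n$ in (\ref{eq-split}) by any $J$-split varieties without changing the definition.

A \emph{$G$-lattice} is a $G$-module which is free of finite rank over $\Z$. Dominant weights of $G$ are partitions $\lambda$ with at most $g$ parts. Let $\lambda'$ be the transposed partition and set
\[
T_\lambda\ :=\ \Lambda^{\lambda'_1}V\otimes\Lambda^{\lambda'_2}V\otimes\cdots .
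\]
It is a self-dual $G$-lattice, and a K\"unneth summand of $H^{|\lambda|}(J^n)$ for every $n\geq\lambda_1$. Given a $G$-lattice $M$, let $M_{\leq l}$ be its intersection with the sum of the irreducible submodules of $M_\Q$ whose highest weights satisfy $|\lambda|\leq l$.

The Theorem rests on three statements. The first two are proven in Section \ref{sec-lattices} and the third in Section \ref{sec-diagonal}.

\begin{lem}
\label{lem-tilting}
Let $M$ be a direct summand of a finite direct sum of $G$-lattices $H^*(J^n)$.
\begin{enumerate}
\item $M_{\leq l}$ is the sum of the images of $G$-homomorphisms $T_\lambda\to M$ with $|\lambda|\leq l$.
\item $M$ is a direct summand of a finite direct sum of lattices $T_\lambda$, where each $\lambda$ is the highest weight of an irreducible submodule of $M_\Q$.
\end{enumerate}
\end{lem}

\begin{lem}
\label{lem-invariants}
Every $G$-invariant class in $H^*(J^n)=\Lambda^*(V^{\oplus n})$ is algebraic.
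\end{lem}

\begin{prop}
\label{prop-split}
If $C$ is Hodge general, then $C^{(n)}$, $U$ and $N$ are $J$-split.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm-main}]
We prove both parts for every $J$-split variety $X$. This suffices, by Proposition \ref{prop-split}.

As $C$ is Hodge general, $G_\Q$ acts canonically on every pure Hodge structure in the tensor category generated by $V_\Q$ and $\Q(1)$. Hodge substructures are the same as subrepresentations, and Hodge classes are the same as invariants. Morphisms of Hodge structures, up to Tate twist, are equivariant. The group $G$ is flat over $\Z$. Hence a saturated Hodge substructure of a $G$-lattice is a $G$-submodule, and $G_\Q$-equivariant maps of $G$-lattices are $G$-equivariant. It follows from (\ref{eq-split}) that $M:=H^k(X)$ is a $G$-lattice to which Lemma \ref{lem-tilting} applies.

1) The first arrow in (\ref{eq-split}) takes an integral Hodge class to a $G$-invariant class, which is algebraic by Lemma \ref{lem-invariants}. The second arrow preserves algebraic classes.

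2) On an irreducible subrepresentation of $M_\Q$ of highest weight $\lambda$, the maximum of $|a-b|$ over the Hodge types $(a,b)$ is $|\lambda|$. Thus $M_{\leq k-2c}$ is the group of classes of Hodge coniveau $\geq c$. By Lemma \ref{lem-tilting}, it is the sum of the images of $G$-homomorphisms
\[
\varphi:\ H^l(J^n)\longrightarrow T_\lambda\longrightarrow H^k(X),\qquad l=|\lambda|\leq k-2c,
\]
where the first arrow is the K\"unneth projection. Poincar\'e duality identifies $\varphi$ with an invariant element of $H^{2ng-l}(J^n)\otimes H^k(X)$. This is an integral Hodge class on the $J$-split variety $J^n\times X$. It is algebraic by part 1.
\end{proof}

\section{Lattices with an action of the symplectic group}
\label{sec-lattices}

Let $B^-\subset G$ be the Borel subgroup of the negative roots and let $\nabla(\lambda):=\mathrm{Ind}_{B^-}^G(\lambda)$ be the dual Weyl module over $\Z$. Its weights are $\leq\lambda$, and its $\lambda$-weight space has rank one. A $G$-lattice is \emph{good} if it has a finite filtration with quotients of the form $\nabla(\lambda)$. We use the following known facts. They hold for the symplectic group of any rank.
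\begin{itemize}
\item A $G$-lattice $M$ is good if and only if $\Ext^i_G(W,M)=0$ for all Weyl modules $W$ and all $i>0$. This holds if and only if the reduction of $M$ modulo every prime has a good filtration \cite[II.B.9]{Ja}.
\item Over a field, a tensor product of modules with good filtrations has a good filtration (Wang, Donkin, Mathieu; see \cite[II.4.21]{Ja}).
\item Over a field, the exterior powers of the standard representation have good filtrations \cite[Appendix A]{Do}, \cite{AR}.
\end{itemize}
Consequently, $T_\lambda$ and $H^*(J^n)$ are good. Direct summands, extensions and tensor products of good lattices are good. So is a torsion free quotient of a good lattice by a good sublattice. The trivial module is a Weyl module, so that
\begin{equation}
\label{eq-H1}
H^1(G,M)=0\qquad\mbox{for every good lattice } M.
\end{equation}

We will also reorder good filtrations, in the usual way. An extension
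\begin{equation}
\label{eq-reorder}
0\to\nabla(\lambda)\to P\to\nabla(\mu)\to0
\end{equation}
splits unless $\mu\geq\lambda$. Indeed, if $\mu\not\geq\lambda$, then $\lambda$ is a maximal weight of $P$, of multiplicity one. The projection of $P$ onto that weight space is $B^-$-equivariant, and Frobenius reciprocity turns it into a retraction $P\to\nabla(\lambda)$.

The lattice $T_\lambda$ has highest weight $\lambda$, with multiplicity one. Hence the factor $\nabla(\lambda)$ can be moved to the top of a good filtration of $T_\lambda$. We get a surjection with good kernel
\begin{equation}
\label{eq-top}
T_\lambda\longrightarrow\nabla(\lambda).
\end{equation}
By Frobenius reciprocity it is, up to sign, the only $G$-homomorphism which is an isomorphism on the $\lambda$-weight spaces.

\begin{proof}[Proof of Lemma \ref{lem-tilting}]
We first show that a good lattice $P$, with factors $\nabla(\lambda^1),\dots,\nabla(\lambda^s)$, admits a surjection
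\begin{equation}
\label{eq-cover}
T_{\lambda^1}\oplus\dots\oplus T_{\lambda^s}\longrightarrow P
\end{equation}
with good kernel. Write $0\to P'\to P\to\nabla(\lambda^s)\to0$. The surjection (\ref{eq-top}) lifts to a map $T_{\lambda^s}\to P$, because $H^1(G,T_{\lambda^s}^\vee\otimes P')$ vanishes by (\ref{eq-H1}). Add to this lift the surjection onto $P'$ given by induction. The sum is surjective, and its kernel is an extension of two good lattices.

1) The inequality $\mu\geq\lambda$ implies $|\mu|\geq|\lambda|$, since the coordinates of a simple root add up to $0$ or $2$. Using (\ref{eq-reorder}), we can thus find a good filtration of $M$ in which the factors with $|\lambda|\leq l$ come first. They form a saturated sublattice, which must be $M_{\leq l}$. Now apply (\ref{eq-cover}) to $P=M_{\leq l}$.

2) Apply (\ref{eq-cover}) to $P=M$, and let $K$ be the kernel. The dual $M^\vee$ is good, because $H^*(J^n)$ is self-dual. Hence $H^1(G,M^\vee\otimes K)=0$, and the surjection splits.
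\end{proof}

The next proof shows that the invariants in $\Lambda^*(V^{\oplus n})$ are spanned by products of divided powers of invariants of degree two. This algebraic fact belongs to characteristic free invariant theory \cite{DP} and Howe duality \cite{AR}. For divided powers of cycle classes on Jacobians, see also \cite{BG}.

\begin{proof}[Proof of Lemma \ref{lem-invariants}]
Let $e_a,f_a$, $1\leq a\leq g$, be a symplectic basis of $V$, so that $\theta=\sum e_af_a$ is the class of the theta divisor. Let $e_{a,i},f_{a,i}$ be the pullbacks from the $i$-th factor of $J^n$. Let $x=(x_{ij})$ be the generic symmetric $n\times n$ matrix and $\Z[x]$ the polynomial ring in its entries. Set
\[
\theta_x\ :=\ \sum_{a=1}^g\sum_{i,j=1}^n x_{ij}\,e_{a,i}f_{a,j}.
\]
Expanding the exponential, we get
\begin{equation}
\label{eq-minors}
\exp(\theta_x)\ =\ \prod_{a=1}^g\ \sum_{|I|=|I'|}\pm\det(x_{I,I'})\,e_{a,I}f_{a,I'}\ \in\ \Z[x]\otimes H^*(J^n),
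\end{equation}
where $I$ and $I'$ range over subsets of $\{1,\dots,n\}$. Let $A\subset H^*(J^n)$ be the group of all contractions of this tensor with linear forms $\Z[x]\to\Z$. Let $R\subset\Z[x]$ be the group of its contractions with linear forms $H^*(J^n)\to\Z$.

\emph{The classes in $A$ are algebraic.} For $v\in\Z^n$, let $\sigma_v:J^n\to J$ send $(z_i)$ to $\sum v_iz_i$. Then $\sigma_v^*\theta=\theta_{vv^t}$. Let $v$ range over the standard basis vectors and the sums of two distinct ones. The matrices $vv^t$ then form a basis of the group of integral symmetric matrices. Writing $x=\sum y_v\,vv^t$, we have $\Z[x]=\Z[y]$ and
\[
\exp(\theta_x)\ =\ \prod_v\ \sum_{k=0}^g y_v^k\,\sigma_v^*\left(\theta^k/k!\right).
\]
By Poincar\'e's formula, $\theta^k/k!$ is the class of the image of $C^{(g-k)}$ in $J$.

\emph{The group $A$ consists of all the invariants.} By Weyl's first fundamental theorem, the invariants in $H^*(J^n,\Q)$ are generated by those of degree two. The latter are spanned by the classes $\sigma_v^*\theta$. So $A_\Q$ is the space of invariants, and it remains to prove that $A$ is saturated in $H^*(J^n)$. The Smith normal form of the tensor (\ref{eq-minors}) shows that this holds if and only if $R$ is saturated in $\Z[x]$. By (\ref{eq-minors}), $R$ is spanned by the products of $g$ minors of $x$, the empty minor being $1$.

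Let $\mathrm{LG}$ be the Lagrangian Grassmannian of $\Z^{2n}$, over $\Z$, with its Pl\"ucker line bundle $\OO(1)$. The graphs of symmetric matrices form an open subscheme $\mathrm{Spec}\,\Z[x]$. On it the Pl\"ucker coordinates are the minors of $x$, up to sign. Hence $R$ is the image of the composition
\[
\left(\Lambda^n\Z^{2n}\right)^{\otimes g}\longrightarrow H^0(\mathrm{LG},\OO(g))\longrightarrow\Z[x].
\]
For the group $\Sp_{2n}$ and the partition $\lambda=(g,\dots,g)$ with $n$ parts, the first two terms are $T_\lambda$ and $\nabla(\lambda)$. The first arrow takes the highest weight vector to the $g$-th power of a Pl\"ucker coordinate, which is non-zero modulo every prime. It is therefore the surjection (\ref{eq-top}), up to sign.

The image of the second arrow is saturated. Indeed, suppose that a prime $\ell$ divides the restriction of a section $s$. Then $s$ vanishes on a dense open subset of the integral scheme $\mathrm{LG}_{\mathbb F_\ell}$, and so on all of it. Thus $\ell$ divides $s$. We conclude that $R$ is saturated.
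\end{proof}

\section{Extending the class of the diagonal}
\label{sec-diagonal}

Let $Q(r,e)$ be the Quot scheme of torsion quotients of length $e$ of $\OO_C^{\oplus r}$. It is a smooth projective variety, and $Q(1,e)=C^{(e)}$. Below, $\pi$ denotes any projection with fiber $C$. We omit pullbacks by projections from the notation.

\begin{lem}
\label{lem-transfer}
Let $j:M\hookrightarrow\overline M$ be a dense open subset of a smooth connected projective variety of dimension $m$. Let $\E$ be a vector bundle on $M\times C$, of rank $r$ and of degree $d$ along $C$. Assume that the class of the graph of $j$ in $H^{2m}(\overline M\times M)$ is
\begin{equation}
\label{eq-diagonal}
c_m\left(\pi_!(\xi\cdot\E)\right),
\end{equation}
for some class $\xi$ in the Grothendieck group of algebraic vector bundles on $\overline M\times C$. Then, for $n$ large and $Q:=Q(r,rn-d)$, the restriction $j^*$ is a composition of degree preserving algebraic homomorphisms
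\[
H^*(\overline M)\ \stackrel{Z_*}{\longrightarrow}\ H^*(Q)\ \stackrel{B_*}{\longrightarrow}\ H^*(M).
\]
\end{lem}

\begin{proof}
Fix a reduced divisor $D$ of degree $m+1$ on $C$. Choose $n$ so that $H^1(C,E^\vee(np-D))=0$ for all members $E$ of the family $\E$. Let $W\to M$ be the vector bundle with fibers $\Hom(E,\OO_C(np)^{\oplus r})$. Let $W^0\subset W$ be the open set of injective homomorphisms, with projection $\rho:W^0\to M$.

Restriction to $D$ maps each fiber of $W$ onto a sum of $m+1$ spaces of square matrices. A homomorphism which is not injective goes to a tuple of singular matrices. So the complement of $W^0$ has codimension at least $m+1$, and $\rho^*:H^*(M)\to H^*(W^0)$ is injective.

Regard $Q$ as the scheme of subsheaves of $\OO_C(np)^{\oplus r}$ of rank $r$ and degree $d$, and let $\F$ be the universal subsheaf. It is locally free. Taking images defines a morphism $q:W^0\to Q$ with $q^*\F\cong\rho^*\E$. Set
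\[
Z\ :=\ c_m\left(\pi_!(\xi\cdot\F)\right)\ \in\ CH^m(\overline M\times Q).
\]
The classes $Z$ and (\ref{eq-diagonal}) have the same pullback to $\overline M\times W^0$. Hence $q^*Z_*=\rho^*j^*$.

The pullback $CH^*(Q\times M)\to CH^*(Q\times W^0)$ is surjective, because $W^0$ is open in a vector bundle over $M$. Choose a cycle $B$ which pulls back to the class of the graph of $q$. Then $\rho^*B_*=q^*$. We get $\rho^*B_*Z_*=\rho^*j^*$, and the Lemma follows from the injectivity of $\rho^*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-split}]
\emph{Step 1: Symmetric powers.} Let $\mathcal D\subset C^{(n)}\times C$ be the universal divisor. Consider the rank $n$ bundle on $C^{(n)}\times C^{(n)}$ with fiber $H^0(\OO_C(D_2)|_{D_1})$ at $(D_1,D_2)$. The zero scheme of its tautological section represents the condition $D_1\subset D_2$, and so it is the diagonal. Thus Lemma \ref{lem-transfer} applies with
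\[
M=\overline M=C^{(n)},\qquad \xi=[\OO_{\mathcal D}],\qquad \E=\OO(\mathcal D).
\]
The identity of $H^*(C^{(n)})$ therefore factors algebraically through $H^*(C^{(e)})$, for all large $e$. For $e\geq 2g-1$, the variety $C^{(e)}$ is the projectivization of a vector bundle on $J$, and so it is $J$-split. Hence $C^{(n)}$ is $J$-split.

\emph{Step 2: Quot schemes.} A general one-parameter subgroup of the diagonal torus of $\mathrm{GL}_r$ acts on $Q(r,e)$ with fixed components $C^{(e_1)}\times\dots\times C^{(e_r)}$, where $\sum e_i=e$ \cite{BGL}. The integral Chow motive of a smooth projective variety with a $\C^*$-action is a direct sum of Tate twists of the motives of the fixed components (Bia{\l}ynicki-Birula, Karpenko; see \cite[\S3]{Br}). By Step 1, $Q(r,e)$ is $J$-split.

\emph{Step 3: The moduli space $U$.} Let $\E$ be a universal bundle and $m:=\dim U=r^2(g-1)+1$. The extension groups of pairs of bundles are computed by a map $K^0\to K^1$ of vector bundles on $U\times U$, whose ranks differ by $m-1$. Its degeneracy scheme is the diagonal. Porteous' formula identifies the integral class of the diagonal with $c_m(K^1-K^0)$ \cite{Be}. This is (\ref{eq-diagonal}) with $M=\overline M=U$ and $\xi=-[\E^\vee]$. By Lemma \ref{lem-transfer} and Step 2, $U$ is $J$-split.

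\emph{Step 4: Fixed determinant.} Only this step uses the assumption that $C$ is Hodge general. Let $\iota:N\hookrightarrow U$ be the inclusion. We will show that the diagonal of $N$ extends to an algebraic class on $U\times U$.

By \cite[\S9]{AB}, $H^*(N)$ is torsion free and $\iota^*$ is surjective over $\Q$. The fibration $\det:U\to\mathrm{Pic}^d(C)$ therefore has trivial monodromy on $H^*(N)$. Its Leray spectral sequence has a torsion free $E_2$-term and degenerates over $\Q$, so it degenerates over $\Z$. We get an exact sequence
\[
0\to K\to H^*(U)\stackrel{\iota^*}{\longrightarrow}H^*(N)\to0,
\]
where $K$ is the ideal generated by the pullback of $H^1(\mathrm{Pic}^d(C))\cong V$. By the Leray--Hirsch theorem, the powers of $K$ filter its part $K_k$ of degree $k$ with quotients
\begin{equation}
\label{eq-leray}
\Lambda^iV\otimes H^{k-i}(N),\qquad i\geq1.
\end{equation}
The powers of $K$ are saturated Hodge substructures. Thus all these groups are $G$-lattices, and all the maps are equivariant.

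We claim that $K_k$ and $H^k(N)$ are good for all $k$. Assume that $H^{k'}(N)$ is good for $k'<k$. Then the lattices (\ref{eq-leray}) are good, and so is $K_k$. The lattice $H^k(U)$ is good by Step 3. Hence so is the torsion free quotient $H^k(N)$. This proves the claim.

The kernel of the surjection
\[
(\iota\times\iota)^*:\ H^*(U\times U)\longrightarrow H^*(N\times N)
\]
is an extension of $H^*(N)\otimes K$ by $K\otimes H^*(U)$, and so it is good. By (\ref{eq-H1}), the class of the diagonal of $N$ lifts to a $G$-invariant class $\Xi$ of the same degree. It is an integral Hodge class on the $J$-split variety $U\times U$. By Lemma \ref{lem-invariants} and (\ref{eq-split}), $\Xi$ is algebraic. The equality $(\iota\times\iota)^*\Xi=[\Delta_N]$ says that
\begin{equation}
\label{eq-section}
\iota^*\circ\Xi_*\circ\iota_*\ =\ \mathrm{id}_{H^*(N)}.
\end{equation}
Hence $N$ is $J$-split.
\end{proof}

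\section{The Hitchin moduli space}
\label{sec-higgs}

Let $\Hit$ be the moduli space of stable Higgs bundles $(E,\phi:E\to E\otimes\omega_C)$ of coprime rank $r$ and degree $d$. It is smooth and quasi-projective. The group $\C^*$ acts by scaling $\phi$. The Hitchin map is proper, and it is equivariant for an action with positive weights on its target \cite{Ni}. So the fixed locus is complete, and $\lim_{t\to0}t\cdot z$ exists in $\Hit$ for every $z\in\Hit$. The Hodge structure on $H^k(\Hit)$ is pure, as the proof below will recall.

\begin{thm}
\label{thm-higgs}
If $C$ is Hodge general, then both parts of Theorem \ref{thm-main} hold for $X=\Hit$. In particular, every integral class of Hodge coniveau $\geq c$ on $\Hit$ has strong coniveau $\geq c$.
\end{thm}

\begin{proof}
Let $\tau:S\to C$ be the projective completion of the cotangent bundle, with section at infinity $D_\infty$. We use the following results of Markman \cite[\S4]{Ma1}. The variety $\Hit$ is open in a projective fine moduli space of stable one-dimensional sheaves on $S$, and consists of sheaves supported away from $D_\infty$. Let $\overline\Hit$ be a projective resolution of the closure of $\Hit$, which is an isomorphism over $\Hit$. Let $j:\Hit\to\overline\Hit$ be the inclusion. Denote by $\overline\G$ and $\G$ the pullbacks of the universal sheaf to $\overline\Hit\times S$ and to $\Hit\times S$. Then the class of the graph of $j$ is
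\begin{equation}
\label{eq-markman}
c_m\left(-\varpi_!\left(\overline\G^\vee\cdot\G\right)\right),\qquad m=\dim\Hit .
\end{equation}
Here $\varpi$ is the projection from $\overline\Hit\times S\times\Hit$ along $S$, and the dual and the product are taken in the Grothendieck group. The formula comes from \cite[Lemma 4]{Ma1} and holds with integer coefficients (see also \cite{Ma2}). The $\C^*$-action on $\Hit$ is induced by one on $S$, and we choose the resolution to be equivariant.

The push-forward $\E:=\tau_*\G$ is the vector bundle underlying a universal Higgs bundle. The spectral correspondence \cite{BNR} provides a resolution
\[
0\to\tau^*(\E\otimes\omega_C^{-1})(-D_\infty)\to\tau^*\E\to\G\to0 .
\]
By the projection formula, (\ref{eq-markman}) has the form (\ref{eq-diagonal}), with
\[
\xi\ =\ -\tau_!\left(\overline\G^\vee\cdot\left(1-[\tau^*\omega_C^{-1}(-D_\infty)]\right)\right).
\]
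Lemma \ref{lem-transfer} yields a factorization $j^*=B_*Z_*$ through the cohomology of a Quot scheme $Q$.

Next we construct a right inverse of $j^*$. A fixed component $F$ of $\overline\Hit$ which meets $\Hit$ lies in $\Hit$, because $F\cap\Hit$ is complete and open in $F$. Since $\Hit$ is open and invariant, it contains the attracting set $F^+$ of $F$. Since limits exist in $\Hit$, it is the union of these attracting sets. By the theorem of Bia{\l}ynicki-Birula, each $F^+\to F$ is an affine bundle, and the sets $F^+$ are the successive differences of a filtration of $\Hit$ by closed subsets. The closure of the graph of $F^+\to F$ in $F\times\overline\Hit$ defines a homomorphism
\[
u_F:\ H^{k-2\,\mathrm{codim}\,F^+}(F)\longrightarrow H^k(\overline\Hit).
\]
These cycles split the Borel--Moore homology sequences of the filtration, as in \cite[\S3]{Br}. Hence $j^*u$ is an isomorphism onto $H^k(\Hit)$, where $u:=\bigoplus_{F\subset\Hit}u_F$. In particular, $H^k(\Hit)$ is pure, and $s:=u\,(j^*u)^{-1}$ is a morphism of integral Hodge structures with $j^*s=\mathrm{id}$.

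Let $x\in H^k(\Hit)$ have Hodge coniveau $\geq c$. Then so does $Z_*s(x)\in H^k(Q)$. The variety $Q$ is $J$-split, and Theorem \ref{thm-main} was proven for all such varieties. So $Z_*s(x)=\sum\Gamma_*(y)$, with $y\in H^l(J^n)$ and $l\leq k-2c$. We get
\[
x\ =\ B_*Z_*s(x)\ =\ \sum(B\circ\Gamma)_*(y).
\]
This is part 2, and part 1 is the case $k=2c$. Every closed subvariety of $J^n\times\Hit$ is proper over $\Hit$. The last assertion thus follows as in Corollary \ref{cor-coniveau}.
\end{proof}

\section{Specialization to an arbitrary curve}
\label{sec-special}

We now drop the assumption that $C$ is Hodge general. Tensor product defines an \'etale covering $J\times N\to U$ of degree $r^{2g}$. It induces an isomorphism of rational cohomology, but not of integral cohomology when $r>1$. The first part of the next Theorem replaces it by a correspondence.

\begin{thm}
\label{thm-special}
Let $C$ be any smooth connected complex projective curve of genus $g\geq2$, and let $r$ and $d$ be coprime.
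\begin{enumerate}
\item There are mutually inverse degree preserving algebraic isomorphisms between $H^*(J\times N)$ and $H^*(U)$.
\item The identity of $H^k(N)$ is a finite sum of compositions of algebraic homomorphisms
\[
H^k(N)\longrightarrow H^l(J^{r-1})\longrightarrow H^k(N),
\]
where $l\equiv k$ modulo $2$ and $3l\leq\min\{k,\ 2\dim N-k\}$.
\end{enumerate}
\end{thm}

\begin{cor}
\label{cor-special}
For every $C$, the integral Hodge conjecture holds on $N$ for cycles of dimension $\leq5$ and for cycles of codimension $\leq5$. It holds in all degrees on $N$ if it holds on $J^{r-1}$. It holds in all degrees on $U$ if it holds on $J^r$.
\end{cor}

\begin{proof}
In the stated range, the integer $l$ is even and $3l\leq10$. So $l$ is $0$ or $2$, and the Lefschetz theorem on $(1,1)$-classes applies. The second assertion follows from part 2 of the Theorem. The third follows from parts 1 and 2, after taking the product with $J$.
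\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-special}]
Assume first that $C$ is Hodge general.

1) By (\ref{eq-section}) and the Leray--Hirsch theorem, the map
\[
\alpha\otimes\beta\ \longmapsto\ {\det}^*(\alpha)\cdot\Xi_*\iota_*(\beta)
\]
is an isomorphism of integral Hodge structures from $H^*(J\times N)$ to $H^*(U)$. The map and its inverse are given by integral Hodge classes on $J\times N\times U$. Both are algebraic, by Theorem \ref{thm-main}.

2) The ring $H^*(N,\Q)$ is generated by the K\"unneth components of the Chern classes of a universal bundle \cite[\S9]{AB}. The components along $H^0(C)$ and $H^2(C)$ are $G_\Q$-invariant. The components along $H^1(C)$ span quotients of $V_\Q$ in degrees $3,5,\dots,2r-1$. There are none in degree $1$, as the determinant is fixed. Hence $H^k(N,\Q)$ is a quotient of a sum of representations $\Lambda^i(V_\Q^{\oplus(r-1)})$ with $3i\leq k$ and $i\equiv k$ modulo $2$. Each of its highest weights $\lambda$ thus satisfies
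\[
\lambda_1\leq r-1,\qquad 3|\lambda|\leq k,\qquad |\lambda|\equiv k \pmod 2 .
\]
Poincar\'e duality gives $3|\lambda|\leq2\dim N-k$ as well. By part 2 of Lemma \ref{lem-tilting}, $H^k(N)$ is a direct summand of a sum of the corresponding $G$-lattices $T_\lambda$. Each $T_\lambda$ is a direct summand of $H^{|\lambda|}(J^{r-1})$. All the equivariant maps involved are algebraic, by Theorem \ref{thm-main} for $J^{r-1}\times N$.

Now let $C$ be arbitrary. After tensoring with a line bundle we may assume that $L=\OO_C(dp)$. Choose an irreducible family of smooth pointed curves, over a base $\mathcal B$, which contains $(C,p)$ and dominates the moduli space of curves. The varieties $J$, $U$ and $N$, and their products, form smooth projective families over $\mathcal B$.

Finite collections of subschemes in fibers of these families are parametrized by fiber products of relative Hilbert schemes. These have countably many irreducible components in all, each proper over $\mathcal B$. Choose $b\in\mathcal B$ outside the images of the components which do not surject onto $\mathcal B$, and such that the curve $C_b$ is Hodge general. The finitely many subvarieties occurring in the cycles constructed above for $C_b$ then move together, in a flat family over an irreducible base which surjects onto $\mathcal B$. Their cohomology classes are locally constant in this family. The identities in parts 1 and 2 therefore hold for the resulting cycles over the curve $C$.
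\end{proof}

\end{document}
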